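\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}

\title{Current groups and fixed points on mixed norm spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $q>2$ and $1\le p<q$, we construct a finitely generated group which has a
fixed point whenever it acts isometrically on an $L^r$ space, $1\le r<\infty$,
but has an unbounded isometric action on $L^p(L^q)$. We also show that the
exponents $r$ for which the Koopman representation of a nonsingular action on
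$L^r$ has trivial first cohomology need not form an interval. This answers a
question of Marrakchi and de la Salle.
\end{abstract}

\section{Introduction}

In \cite{BFGM}, Bader, Furman, Gelander and Monod proved that higher rank simple
groups and their lattices have property $FL^r$ for all $1<r<\infty$: each of
their isometric actions on an $L^r$ space has a fixed point. They conjectured the
same for all uniformly convex Banach spaces. The conjecture was established, by
quite different methods, in the works of Lafforgue \cite{Laf}, Liao \cite{Liao},
Oppenheim \cite{Opp1}, and de Laat and de la Salle \cite{dLdlS}. For the groups
$\SL_n(\mathbb Z[x_1,\dots,x_k])$ too, the $L^r$ spaces were treated first
\cite{Mim} and the uniformly convex spaces much later \cite{Opp2}.

Among $L^r$ spaces there is a transfer principle valid for all groups. Marrakchi
and de la Salle \cite{MS} showed that an unbounded action on an $L^r$ space gives
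one on an $L^{r'}$ space for every $r'>r$. One may ask whether a similar
principle leads from $L^r$ spaces to other uniformly convex spaces. The nearest
ones are the Banach lattices $L^p(L^q)$, which appear as soon as an action on
$L^q$ is induced. We know of no published example of a group having $FL^r$ for
all $r$ and failing the fixed point property on one of these, or on any other
uniformly convex space. Our main result (Theorem \ref{thmMain}) is the following.

\begin{quote}
\emph{Let $2<q<\infty$ and $1\le p<q$. Some finitely generated group has $FL^r$
for all $1\le r<\infty$ and acts isometrically on $L^p(L^q)$ without fixed
point.}
\end{quote}

This applies for instance to $L^2(L^{2+\varepsilon})$. The condition $q>2$ is
necessary. The statement also holds when $p>q>2$ and both exponents are rational.

The transfer principle of \cite{MS} changes the linear part of the action. Its
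authors ask \cite[Section 5.2]{MS} whether this can be avoided: if $\pi_r$ are
the representations on $L^r(X)$ attached to one nonsingular action, is
$\{r: H^1(G,\pi_r)=0\}$ an interval? They prove the corresponding monotonicity for
formal coboundaries, and earlier positive cases are in \cite{LO}. We show
(Theorem \ref{thmCohom}) that the answer is negative: the cohomology can be
nonzero for exactly one $r\in(1,\infty)$.

Here is the idea. For a local field $K$, the linear action of $\SL_n(K)$ on
$K^n\setminus\{0\}$ is, modulo units, the Maharam extension \cite{Mah} of the
projective action. Scalars commute with it and multiply its invariant measure by
a known factor. We consider groups of functions on $K^n\setminus\{0\}$ which are
homogeneous of degree $-s$. Such a group acts on an $L^\alpha$ space with
$\alpha=n/s$. When $\alpha>2$ it has property (T), for the same reason that there
is no stable law of index $\alpha$. We then use two copies of
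$K^n\setminus\{0\}$ with two different indices. A mixed norm has room for both
of them. An action on $L^r$, however, produces a single invariant measure which
would have to scale at two different rates, and this forces a fixed point.

Section \ref{secAffine} collects what we need about affine actions. The groups
are defined in Section \ref{secCurrent}. Property (T) is proved in Section
\ref{secT} and the properties $FL^r$ in Section \ref{secFL}. The unbounded
actions are built in Section \ref{secMixed}, with the help of stable processes.
Section \ref{secCohom} treats the question of Marrakchi and de la Salle.

\section{Affine actions}\label{secAffine}

Banach spaces are real, measure spaces are standard and $\sigma$-finite, and
groups are locally compact and second countable. We write $L^p(L^q)$ for
$L^p([0,1];L^q[0,1])$. An \emph{action} on a Banach space is a continuous action
by affine isometries, $g\cdot x=\pi(g)x+b(g)$. We call $\pi$ its linear part and
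$b$ its cocycle. On a uniformly convex space, an action has a fixed point if and
only if its orbits are bounded.

\subsection{Projections}

Let $E$ be an $L^r$ space, $1<r<\infty$, and $H$ a group of affine isometries of
$E$. By \cite[Proposition 2.6]{BFGM}, $E$ is the direct sum of the space of
$\pi(H)$-invariant vectors and of the closed span $E'_H$ of the vectors
$\pi(h)\xi-\xi$. Let $p_H$ be the projection onto the first summand.

Suppose that $H$ has a fixed point $o$. The closed convex hull of an orbit $Hx$
contains a fixed point, namely its point nearest to $o$. As the hull lies in
$x+E'_H$, it contains no other. We denote this point by $P_Hx$. The map $P_H$ is
affine and $1$-Lipschitz, with linear part $p_H$. It satisfies $P_Hh=P_H$ for
$h\in H$, and $gP_Hg^{-1}=P_{gHg^{-1}}$ for every affine isometry $g$.

We will use the following known results.

\begin{theorem}\label{thmKnown}
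\begin{enumerate}
\item[(a)] Property (T) is equivalent to $FL^2$. It passes to lattices, and a
discrete group with property (T) is finitely generated \cite{BHV}. It implies
$FL^r$ for $1\le r\le2$ \cite[Theorem 1.3]{BFGM}, \cite{BGM}.
\item[(b)] Let $L$ be a countable group with property (T), $\Sigma$ a finite
generating set, and $\pi$ a linear isometric representation of $L$ on an $L^r$
space $E$, $1<r<\infty$. There is $\kappa>0$ such that
$\max_{l\in\Sigma}\|\pi(l)\xi-\xi\|\ge\kappa\|\xi\|$ for all $\xi\in E'_L$
\cite[Theorem A]{BFGM}.
\item[(c)] If $K$ is a local field and $n\ge3$, finite powers of $\SL_n(K)$ have
$FL^r$ for $1<r<\infty$ \cite[Theorem B]{BFGM}.
\item[(d)] For $1<r<\infty$, property $FL^r$ passes to cocompact lattices
\cite[Section 8]{BFGM}.
\end{enumerate}
\end{theorem}

\subsection{Energy}

Fix $r>2$, a countable group $L$ with property (T), and a finite generating set
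$\Sigma$. The \emph{energy} of an action $\rho$ of $L$ on $E=L^r(\Omega,\mu)$ is
\[
\cE(\rho)=\inf_{x\in E}\ \sum_{l\in\Sigma}\|\rho(l)x-x\|^r .
\]
The next lemma is a quantitative form of the splitting theorems for products in
\cite{Sha} and \cite[Theorem C]{BFGM}. The finite measure step of its proof is
known \cite{LO,MS}; we include a short argument.

\begin{lem}\label{lemEnergy}
We have $\cE(\rho)=0$ if and only if $\rho$ has a fixed point. If $\rho_1,\rho_2$
are actions of $L$ on $E$ with commuting images, then
\[
\cE(\rho_1\rho_2)=\cE(\rho_1)+\cE(\rho_2),
\]
where $\rho_1\rho_2$ is the action $l\mapsto\rho_1(l)\rho_2(l)$.
\end{lem}

\begin{proof}
The map $p_L\circ b$ is a homomorphism to a vector space, so it vanishes by
property (T). The infimum can therefore be taken over $E'_L$. If it is zero, a
minimizing sequence in $E'_L$ is Cauchy by Theorem \ref{thmKnown}(b), and its
limit is fixed. The converse is clear.

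For the second claim, assume first that $\rho_2$ has a fixed point, and let
$P=P_{\rho_2(L)}$. This map commutes with $\rho_1$, and $P\rho_2(l)=P$. Hence
$\|\rho_1(l)Px-Px\|$ is at most $\|\rho_1(l)x-x\|$ and at most
$\|\rho_1(l)\rho_2(l)x-x\|$. So $\cE(\rho_1)$ and $\cE(\rho_1\rho_2)$ can both be
computed on the fixed set of $\rho_2$, where the two actions agree. The formula
follows in this case, and likewise if $\rho_1$ has a fixed point.

In general, let $\pi_i$ and $b_i$ be the linear parts and the cocycles. By the
Banach--Lamperti theorem, the $\pi_i(l)$ are weighted composition operators. The
support of a $\pi_1$-invariant vector is an invariant set, and the restriction of
an invariant vector to an invariant set is invariant. By exhaustion there is a
$\pi_1$-invariant vector $h$ whose support $\Omega_1$ contains the supports of
all the others. Since $\pi_2$ permutes the $\pi_1$-invariant vectors, it preserves
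$\Omega_1$. Both actions thus split over
$L^r(\Omega_1)\oplus L^r(\Omega\setminus\Omega_1)$, and energies add over this
sum. It remains to see that on each summand one of the two actions has a fixed
point.

On $\Omega\setminus\Omega_1$ there is no nonzero $\pi_1$-invariant vector.
Commutation gives
\[
(1-\pi_1(l))\,b_2(l')=(1-\pi_2(l'))\,b_1(l).
\]
Hence $\|b_2(l')\|\le2\kappa^{-1}\max_{l\in\Sigma}\|b_1(l)\|$ for all $l'$, and
$\rho_2$ has a fixed point.

On $\Omega_1$, division by $h$ turns $\pi_1$ into the Koopman representation of
an action preserving the finite measure $|h|^r\mu$. For this measure
$L^r\subset L^2$, so $b_1(l)=\xi-\xi\circ l^{-1}$ for some $\xi\in L^2$. The
truncations $\xi_k=\max(-k,\min(\xi,k))$ satisfy
$\|\xi_k-\xi_k\circ l^{-1}\|_r\le\|b_1(l)\|_r$. Here $p_L$ is the conditional
expectation $\mathbb E$ given the invariant sets, so Theorem \ref{thmKnown}(b)
shows that $\xi_k-\mathbb E\xi_k$ is bounded in $L^r$. Its limit in $L^2$ is
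$\xi-\mathbb E\xi$, which therefore belongs to $L^r$. This is a fixed point of
$\rho_1$.
\end{proof}

\section{Current groups over a Maharam extension}\label{secCurrent}

\subsection{The space}

Let $K=\mathbb F_2((T^{-1}))$, with ring of integers $\cO$ and absolute value
$|\lambda|=2^{\deg\lambda}$. Fix $n\ge3$ and put
\[
S=\SL_n(K),\qquad V=K^n\setminus\{0\},\qquad Z=V/K^\times .
\]
We use the norm $\|x\|=\max|x_i|$ on $K^n$, and the $\SL_n(\cO)$-invariant
probability $\mu$ on $Z$. Since $S$ preserves the Haar measure of $K^n$,
\begin{equation}\label{eqRN}
\frac{d(\mu\circ g)}{d\mu}(K^\times x)=\Bigl(\frac{\|x\|}{\|gx\|}\Bigr)^{n}.
\end{equation}
In other words, $V/\cO^\times$ is the discrete Maharam extension of $(Z,\mu)$.

Two lattices of $S$ will be needed (see \cite{Mar}). The first is
$\SL_n(\mathbb F_2[T])$. It is generated by elementary matrices, so it is
perfect. The second is a cocompact lattice $\Delta$. One can take the norm one
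units of an $\mathbb F_2[T]$-order in a central division algebra of degree $n$
over $\mathbb F_2(T)$ which splits over $K$.

Let $a_0=\operatorname{diag}(T,T^{-1},1,\dots,1)$. For $1\le j\le n$, let $a_j$
be the diagonal matrix with $T^{n-1}$ in position $j$ and $T^{-1}$ elsewhere. We
also write $a_j$ for $(a_j,\dots,a_j)\in S^d$.

\begin{lem}[Mautner]\label{lemMautner}
In an action of $S^d$, a point fixed by $a_j^k$, for some $0\le j\le n$ and
$k\ge1$, is fixed by $S^d$.
\end{lem}

\begin{proof}
One diagonal entry of $a=a_j^k$ is strictly larger in absolute value than the
others. Let $u$ be an elementary matrix, in one of the factors, with its
off-diagonal entry in that row or column. Then $a^mua^{-m}\to1$ as $m$ tends to
$+\infty$ or to $-\infty$. If $ax=x$, then $\|ux-x\|=\|a^mua^{-m}x-x\|$, so
$ux=x$. These matrices $u$ generate $S^d$.
\end{proof}

Our basic set is
\[
D=\{x\in K^n:\ |x_1|=1,\ |x_i|\le1\text{ for }i\ge2\}.
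\]
For every $k\ge1$ there are $g_i\in S$ such that
\begin{equation}\label{eqTiling}
T^kD=\bigsqcup_{i=1}^{2^{nk}}g_iD,\qquad g_1=a_0^k .
\end{equation}
To see this, cut $T^kD$ according to the class of $x_2/x_1$ in $\cO/T^{-2k}\cO$
and the classes of $x_i/x_1$ in $\cO/T^{-k}\cO$ for $i\ge3$. There are $2^{nk}$
pieces. One is $a_0^kD$, and the others are its images under the maps
$x_i\mapsto x_i+c_ix_1$ ($i\ge2$).

\subsection{The groups}

\begin{defn}
Let $L$ be a countable group with a given automorphism $\tau$, and let
$s=(s_1,\dots,s_d)$ be positive integers. The \emph{current group} $N(L,s)$
consists of the locally constant maps $f\colon V^d\to L$ such that
\[
f(\lambda_1z_1,\dots,\lambda_dz_d)=\tau^{s\cdot\deg\lambda}\bigl(f(z_1,\dots,z_d)\bigr)
\qquad\text{for all }\lambda\in(K^\times)^d,
\]
where $s\cdot\deg\lambda=\sum s_j\deg\lambda_j$. The product is pointwise. The
group $S^d$ acts by $f\mapsto f\circ g^{-1}$, and we put
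$G(L,s)=N(L,s)\rtimes S^d$.
\end{defn}

Only $d=1$ and $d=2$ will occur. An element $f$ is determined by its restriction
to the product of the unit spheres, which is compact. Hence $N(L,s)$ is
countable, and its elements have open stabilizers in $S^d$. With the discrete
topology on $N(L,s)$, the group $G(L,s)$ is locally compact and second countable.
If $\Lambda$ is a lattice in $S^d$, then $N(L,s)\rtimes\Lambda$ is a lattice in
$G(L,s)$, and it is cocompact if $\Lambda$ is. We extend $\tau$ to an
automorphism of $G(L,s)$ by $\tau(fg)=(\tau\circ f)g$. It preserves these
lattices.

Call a compact open set $A\subset V^d$ a \emph{section} if, for $z\in A$ and
$\lambda\in(K^\times)^d$, we have $\lambda z\in A$ exactly when all
$|\lambda_j|=1$. For example, $D^d$ is a section. For $l\in L$, let
$\iota_A(l)\in N(L,s)$ be equal to $l$ on $A$ and to $1$ outside
$(K^\times)^dA$. Then $\iota_A$ is a homomorphism, and we denote its image by
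$L_A$. For $g\in S^d$ and $\lambda\in(K^\times)^d$,
\begin{equation}\label{eqIota}
\iota_{gA}(l)=g\,\iota_A(l)\,g^{-1},\qquad
\iota_{\lambda A}=\iota_A\circ\tau^{-s\cdot\deg\lambda}.
\end{equation}
In particular $L_{\lambda A}=L_A$. If a section $A$ is a disjoint union of
sections $A_i$, then the $L_{A_i}$ commute with each other and
$\iota_A(l)=\prod_i\iota_{A_i}(l)$.

\begin{lem}\label{lemGen}
The $S^d$-conjugates of $L_{D^d}$ generate $N(L,s)$.
\end{lem}

\begin{proof}
For $m\ge1$, the set $T^{-(n-1)m}a_1^mD$ is given by $|x_1|=1$ and
$|x_i|\le2^{-nm}$ for $i\ge2$. Its distinct translates under $\SL_n(\cO)$
partition the unit sphere. If $m$ is large, a given $f\in N(L,s)$ is constant on
each product $A$ of $d$ such translates. So $f$ is a product of elements of these
groups $L_A$, which are conjugate to $L_{D^d}$ by \eqref{eqIota}.
\end{proof}

\subsection{A local criterion for fixed points}

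The set $D$ is the intersection of two sets which can be stretched independently
of each other. We use this together with commutators. Commutator relations are
combined with uniform convexity in a related way in \cite{Opp1,dLdlS}.

\begin{prop}\label{propLocal}
Assume that $L$ is perfect and has property (T), and let $1<r<\infty$. An action
of $G(L,s)$ on an $L^r$ space $E$ has a fixed point as soon as $L_{D^d}$ has one.
\end{prop}

\begin{proof}
Write $U=D^d$ and $P=P_{L_U}$. For $m,k\ge0$, let
\[
A_m=(T^ma_2^mD)^d,\qquad A'_k=(T^ka_3^kD)^d .
\]
These sets are obtained from $U$ by relaxing, in each factor, the bound on
$|x_2|$ to $2^{nm}$, or the bound on $|x_3|$ to $2^{nk}$. Their union is a
section and their intersection is $U$. Consequently $L_{A_m}$ and $L_{A'_k}$
normalize $L_U$, and
\begin{equation}\label{eqComm}
[\iota_{A_m}(l),\iota_{A'_k}(l')]=\iota_U([l,l']).
\end{equation}
The projections attached to $L_{A_m}$ and $L_{A'_k}$ are $P_m=a_2^mPa_2^{-m}$ and
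$P'_k=a_3^kPa_3^{-k}$. Their linear parts $p_m$ and $p'_k$ preserve
$E'=E'_{L_U}$.

We first find $c<1$, independent of $m$ and $k$, such that
\begin{equation}\label{eqContr}
\|p_mp'_k\xi\|\le c\|\xi\|\qquad\text{for }\xi\in E'.
\end{equation}
Put $\eta=p'_k\xi\in E'$. This vector is invariant under $\pi(L_{A'_k})$, and
each element of $\pi(L_{A_m})$ moves it by at most $2\|\eta-p_m\eta\|$. By
\eqref{eqComm}, each commutator of $L_U$ moves it by at most $4\|\eta-p_m\eta\|$.
The group $L$ is generated by finitely many commutators. So Theorem
\ref{thmKnown}(b), applied to $L_U$, gives
$\|\eta-p_m\eta\|\ge\frac\kappa4\|\eta\|$. By uniform convexity,
$\|\frac12(\eta+p_m\eta)\|\le c\|\eta\|$, where $c<1$ depends only on $\kappa$
and $r$. Applying $p_m$ to this vector proves \eqref{eqContr}.

Let $\delta(x)=x-Px\in E'$. If $h$ normalizes $L_U$, then
$\delta(hx)=\pi(h)\delta(x)$. It follows that $\delta P_m=p_m\delta$ and
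$\delta P'_k=p'_k\delta$, so
\begin{equation}\label{eqDelta}
\|\delta(P_mP'_kx)\|\le c\|\delta(x)\| .
\end{equation}
By Theorem \ref{thmKnown}(c), the projection $R=P_{S^d}$ exists. By the mean
ergodic theorem and Lemma \ref{lemMautner}, the Ces\`aro means of $(a_2^my)_m$
and of $(a_3^ky)_k$ converge to $Ry$, for every $y\in E$.

Let $x$ be fixed by $S^d$. Then $P'_kx=a_3^kPx$, and the means of this sequence
tend to $RPx$. In the same way, the means of $P_mRPx=a_2^mPRPx$ tend to
$(RP)^2x$. The function $\|\delta(\cdot)\|$ is convex and continuous, so we may
average \eqref{eqDelta} first over $k$ and then over $m$. This gives
\[
\|\delta((RP)^2x)\|\le c\|\delta(x)\| .
\]
Moreover $\|RPx-x\|=\|RPx-Rx\|\le\|\delta(x)\|$, and hence
$\|(RP)^2x-x\|\le2\|\delta(x)\|$. The points $(RP)^{2j}x$ therefore form a Cauchy
sequence. Its limit is fixed by $S^d$ and by $L_U$, and so by $G(L,s)$ in view of
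Lemma \ref{lemGen}.
\end{proof}

\section{Property (T)}\label{secT}

Let $F$ be the group of $6\times6$ signed permutation matrices with an even
permutation and an even number of minus signs. It is perfect and contains $-I$.
Put
\[
B=\mathbb Z[\tfrac12]^6,\qquad L_0=B\rtimes F,\qquad \tau(v,u)=(v/2,u).
\]
The group $L_0$ is perfect, because $-I\in F$ and $2B=B$. In this section $d=1$
and $s$ is a positive integer. We have
\[
G(L_0,s)=\cC\rtimes Q,\qquad Q=G(F,s)=\cF\rtimes S .
\]
Here $\cF$ is the group of locally constant maps $Z\to F$, and $\cC=N(B,s)$ is
the additive group of locally constant maps $h\colon V\to B$ with
$h(\lambda x)=|\lambda|^{-s}h(x)$. We write $gh$ for the image of $h\in\cC$ under
$g\in Q$. Since $F$ is finite, Proposition \ref{propLocal} shows that $Q$ has
$FL^r$ for all $1<r<\infty$.

Let $e_1,\dots,e_6$ be the standard basis of $B$, and let
$f=\iota_D(e_1)\in\cC$.

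\begin{lem}\label{lemOrbit}
The $Q$-orbit of $f$ generates $\cC$.
\end{lem}

\begin{proof}
The function $h=a_2^mf$ equals $2^{-sm}e_1$ on $D$, so
$h-\iota_D(-I)h=2^{1-sm}f$. The group generated by the orbit thus contains
$\mathbb Z[\frac12]f$. Applying constant elements of $\cF$, we see that it
contains $\iota_D(B)$. Lemma \ref{lemGen} concludes.
\end{proof}

\begin{prop}\label{propT}
If $n>2s$, then $G(L_0,s)$ has property (T).
\end{prop}

\begin{proof}
Consider an action on a Hilbert space, and take a $Q$-fixed point as the origin.
The function $\psi(h)=\|h\cdot0\|^2$ on $\cC$ is $Q$-invariant and conditionally
negative definite. It is enough to show that it is bounded. Fix $t>0$. By the
theorems of Schoenberg and Bochner, there is a $Q$-invariant probability $\nu$ on
the dual group of $\cC$ such that
\[
e^{-t\psi(h)}=\int X_h\,d\nu,\qquad\text{where }X_h(\chi)=\chi(h).
\]
Let $\mathbb E$ be the conditional expectation given the $\cF$-invariant sets,
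and put
\[
\phi_h=\mathbb EX_h,\qquad v_h=1-\phi_h^2 .
\]
Since $-I\in\cF$, the function $\phi_h$ is real, and $0\le v_h\le1$. We note three
properties, valid almost everywhere.
\begin{enumerate}
\item[(i)] For $g\in S$, $v_{gh}=v_h\circ g^{-1}$. Indeed, $S$ preserves $\nu$ and
normalizes $\cF$.
\item[(ii)] For an integer $M$, $v_{Mh}\le M^2v_h$. Indeed, $h\mapsto\phi_h^2$ is
almost surely positive definite, and $1-\cos M\theta\le M^2(1-\cos\theta)$.
\item[(iii)] If $h$ and $h'$ have disjoint supports, then
$1-v_{h+h'}=(1-v_h)(1-v_{h'})$.
\end{enumerate}
To check (iii), split $Z$ into the support of $h$ and its complement. Then
$\cF=\cF_1\times\cF_2$, where $\cF_1$ fixes $h'$ and $\cF_2$ fixes $h$. The
corresponding conditional expectations $\mathbb E_1,\mathbb E_2$ commute, and
their product is $\mathbb E$. So
$\mathbb E_1(X_hX_{h'})=X_{h'}\mathbb E_1X_h=X_{h'}\phi_h$, and applying
$\mathbb E$ gives $\phi_{h+h'}=\phi_h\phi_{h'}$.

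Let $M=2^{2s}$ and $J=2^{2n}$. Since $n\ge2s+1$, we have $J\ge4M^2$. By
\eqref{eqTiling} with $k=2$ and by \eqref{eqIota},
\[
Mf=\sum_{i=1}^Jg_if,
\]
and the summands have disjoint supports. Put $f_i=M^{-1}g_if\in\cC$. On the set
$\{v_f\le\frac12\}$, property (iii) gives
$\sum_iv_{f_i}\le-\log(1-v_f)\le2v_f$. Then (i) and (ii) give
\begin{equation}\label{eqDrift}
\frac1J\sum_{i=1}^Jv_f\circ g_i^{-1}\le\frac{M^2}J\sum_{i=1}^Jv_{f_i}\le\frac12v_f
\qquad\text{on }\{v_f\le\tfrac12\}.
\end{equation}
Therefore $w=\min(v_f,\frac12)$ satisfies $\frac1J\sum_iw\circ g_i^{-1}\le w$
almost everywhere, with strict inequality where $0<v_f\le\frac12$. The two sides
have the same integral. Hence $v_f>\frac12$ almost everywhere outside the set
$Y=\{v_f=0\}$.

By \eqref{eqDrift}, $Y\subset g_1Y$ modulo null sets, and so $Y$ is invariant
under $g_1=a_0^2$. The representation of $S$ on $L^2(\nu)$ is continuous, since
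the functions $X_h$ have open stabilizers. By Lemma \ref{lemMautner}, $Y$ is
invariant under $S$. It is also invariant under $\cF$, hence under $Q$.

On $Y$ we have $\phi_f=\pm1$, so $\chi(f)=\pm1$ for almost every $\chi\in Y$. By
invariance and Lemma \ref{lemOrbit}, almost every $\chi\in Y$ takes only the
values $\pm1$. Since $2\cC=\cC$, such a character is trivial. For any $h\in\cC$
we obtain
\[
1-e^{-t\psi(h)}\le2\nu(Y^c)\le4\int v_f\,d\nu\le8\int(1-\phi_f)\,d\nu
=8\bigl(1-e^{-t\psi(f)}\bigr).
\]
Dividing by $t$ and letting $t\to0$, we get $\psi(h)\le8\psi(f)$.
\end{proof}

For $n>2s$, we now set
\begin{equation}\label{eqL1}
L_1=N(L_0,s)\rtimes\SL_n(\mathbb F_2[T]).
\end{equation}
This is a lattice in $G(L_0,s)$, so it has property (T). It is generated by
perfect subgroups, so it is perfect. It carries the automorphism $\tau$, and we
can repeat the construction with $L_1$ in place of $L_0$.

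\section{Fixed points on $L^r$ spaces}\label{secFL}

\begin{theorem}\label{thmFL}
Let $L$ be a countable perfect group with property (T), with any automorphism
$\tau$, and let $s=(s_1,s_2)$ with $s_1\ne s_2$. Then $G(L,s)$ and its lattice
$N(L,s)\rtimes\Delta^2$ have $FL^r$ for all $1\le r<\infty$. The lattice is
finitely generated.
\end{theorem}

\begin{proof}
Since $L$ has $FL^2$, so does $G(L,s)$, by Proposition \ref{propLocal}.

Let $r>2$, and let $\rho$ be an action of $G(L,s)$ on an $L^r$ space. Fix a
finite generating set of $L$, and for each section $A\subset V^2$ put
\[
m(A)=\cE(\rho\circ\iota_A).
\]
This set function is finite. It is $S^2$-invariant by \eqref{eqIota}, and
finitely additive by Lemma \ref{lemEnergy}. So \eqref{eqTiling} gives
\[
m(T^{s_2}D\times D)=2^{ns_2}m(D^2),\qquad m(D\times T^{s_1}D)=2^{ns_1}m(D^2).
\]
On the other hand, by \eqref{eqIota},
\[
\iota_{T^{s_2}D\times D}=\iota_{D^2}\circ\tau^{-s_1s_2}=\iota_{D\times T^{s_1}D}.
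\]
The two energies are thus equal, and $m(D^2)=0$. By Lemma \ref{lemEnergy},
$L_{D^2}$ has a fixed point. By Proposition \ref{propLocal}, so does $G(L,s)$.

The statements about the lattice and about $r<2$ follow from Theorem
\ref{thmKnown}(d) and (a).
\end{proof}

\section{Actions on mixed norm spaces}\label{secMixed}

\subsection{Homogeneous actions}

\begin{defn}
An action of a group with a given automorphism $\tau$ is \emph{homogeneous} if
$\pi\circ\tau=\pi$, $b\circ\tau=b/2$ and $b\ne0$.
\end{defn}

A homogeneous action is unbounded, since $b\circ\tau^{-k}=2^kb$. Such actions
pass to current groups by integration, as in the classical construction of
\cite{VGG}.

\begin{lem}\label{lemHom}
Suppose that $L$ has a homogeneous action on a separable Banach space $E$, and
that $\alpha_j=n/s_j\ge1$ for all $j$. For every lattice $\Lambda$ of $S^d$, the
group $N(L,s)\rtimes\Lambda$ has a homogeneous action on $L^{\alpha_1}(Z;E)$ if
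$d=1$, and on $L^{\alpha_1}(Z;L^{\alpha_2}(Z;E))$ if $d=2$.
\end{lem}

\begin{proof}
By restriction to unit vectors, identify the functions $Z^d\to E$ with the
functions $\xi\colon V^d\to E$ such that
$\xi(\lambda z)=\prod_j|\lambda_j|^{-s_j}\xi(z)$. For $g\in\Lambda$ and
$f\in N(L,s)$, put
\[
(g\cdot\xi)(z)=\xi(g^{-1}z),\qquad (f\cdot\xi)(z)=\pi(f(z))\xi(z)+b(f(z)).
\]
The first map is an isometry by \eqref{eqRN}, applied in each variable, because
$\alpha_js_j=n$. The second preserves the homogeneity condition because
$\pi\circ\tau=\pi$ and $b\circ\tau=b/2$. It is an affine isometry, since $f$
takes finitely many values on unit vectors. These formulas define an action of
the semidirect product. Its cocycle is $fg\mapsto b\circ f$, so it is
homogeneous.
\end{proof}

\subsection{Stable embeddings}

Lemma \ref{lemHom} only produces rational exponents. We reach the others through
stable laws. Their use for embeddings goes back to \cite{BDK}, and the series
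below is that of \cite{LWZ}. To make the embedding equivariant, we use Roy's
description \cite{Roy} of a stationary stable process by the Poisson suspension
of a Maharam extension.

Let $(X,\mu)$ be a probability space and $E$ a nonzero separable Banach space. A
linear isometry $\gamma$ of $L^\alpha(X;E)$ is \emph{fibred} if it has the form
\[
(\gamma\xi)(\gamma x)=w(\gamma,x)^{-1/\alpha}\,u(\gamma,x)\,\xi(x),\qquad
w(\gamma,\cdot)=\frac{d(\mu\circ\gamma)}{d\mu}.
\]
Here $x\mapsto\gamma x$ is a nonsingular automorphism of $X$, and
$u(\gamma,\cdot)$ is a measurable field of surjective linear isometries of $E$.
Both are determined almost everywhere by the isometry. Suppose that
$E=L^\alpha(X';E')$ and that $u(\gamma,\cdot)$ takes countably many values, all
fibred. Then $\gamma$ is a fibred isometry of $L^\alpha(X\times X';E')$, over a
skew product.

\begin{lem}\label{lemStable}
Let $1\le p<\alpha<q<\infty$, and let $H$ be a countable group of fibred
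isometries of $L^\alpha(X;E)$. There are a nonatomic probability space $\Omega$, a
representation of $H$ by fibred isometries of $L^p(\Omega;\ell^q(E))$, and an
$H$-equivariant linear isometric embedding
\[
L^\alpha(X;E)\longrightarrow L^p(\Omega;\ell^q(E)).
\]
\end{lem}

\begin{proof}
The Maharam extension $\gamma(x,t)=(\gamma x,\,t\,w(\gamma,x)^{1/\alpha})$
preserves the measure $\mu\otimes t^{-1-\alpha}dt$ on $X\times(0,\infty)$. Let
$\Omega$ be the space of configurations, with the law of the Poisson process of
this intensity. Then $H$ acts on $\Omega$ and preserves its measure. List the
points of $\omega\in\Omega$ as $(x_i,t_i)_{i\ge1}$ with $t_1>t_2>\cdots$, and put
\[
(\Phi\xi)(\omega)=\bigl(t_i\,\xi(x_i)\bigr)_{i\ge1}.
\]
For $\theta>0$, the Laplace functional of the Poisson process gives
\[
\int_\Omega\exp\Bigl(-\theta\sum_it_i^q\|\xi(x_i)\|^q\Bigr)d\omega
=\exp\bigl(-c\,\theta^{\alpha/q}\|\xi\|^\alpha\bigr),\qquad
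c=\int_0^\infty\frac{1-e^{-t^q}}{t^{1+\alpha}}\,dt<\infty .
\]
So $\|(\Phi\xi)(\omega)\|_{\ell^q(E)}$ has the law of $\|\xi\|W^{1/q}$, where $W$
is a fixed positive stable variable of index $\alpha/q$. Since $p<\alpha$, the
moment of order $p/q$ of $W$ is finite. A constant multiple of $\Phi$ is
therefore an isometric embedding.

If $\gamma$ sends the $i$th point of $\omega$ to the $j$th point of
$\gamma\omega$, let $U(\gamma,\omega)$ send the $i$th coordinate of $\ell^q(E)$ to
the $j$th by the map $u(\gamma,x_i)$. This is a cocycle of isometries of
$\ell^q(E)$, so it defines a representation by fibred isometries. The $j$th
coordinate of $\Phi(\gamma\xi)(\gamma\omega)$ is
\[
t_i\,w(\gamma,x_i)^{1/\alpha}\,(\gamma\xi)(\gamma x_i)=u(\gamma,x_i)\,t_i\,\xi(x_i),
\]
which shows that $\Phi$ is equivariant.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thmMain}
Let $2<q<\infty$. Assume that $1\le p<q$, or that $p>q$ and both numbers are
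rational. There is a finitely generated group which has $FL^r$ for all
$1\le r<\infty$ and has an isometric action with unbounded orbits on $L^p(L^q)$.
\end{theorem}

\begin{proof}
If $p>q$, let $\alpha_1=p$ and $\alpha_2=q$. If $p<q$, choose rational numbers
with
\[
\max(p,2)<\alpha_1<\alpha_2<q .
\]
Take $n\ge3$ such that $s_1=n/\alpha_1$ and $s_2=n/\alpha_2$ are integers. Then
$n>2s_2$. Let $L_1$ be the group \eqref{eqL1} with $s=s_2$, and put
\[
\Gamma=N(L_1,(s_1,s_2))\rtimes\Delta^2 .
\]
By Theorem \ref{thmFL}, $\Gamma$ is finitely generated and has $FL^r$ for all
$r$.

Let $E_0=L^q([0,1];\ell^q_6)$, which is isometric to $L^q[0,1]$. The formula
$(v,u)\cdot\xi=u\xi+v$ defines a homogeneous action of $L_0$ on $E_0$. By Lemma
\ref{lemHom}, $L_1$ has a homogeneous action on $E_1=L^{\alpha_2}(Z;E_0)$. By the
same lemma, $\Gamma$ has a homogeneous, hence unbounded, action on
\[
L^{\alpha_1}(Z;E_2),\qquad\text{where }
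E_2=L^{\alpha_2}(Z;E_1)=L^{\alpha_2}(Z^2;E_0).
\]
If $p>q$, this space is isometric to $L^p(L^q)$ and we are done.

Let $p<q$. Lemma \ref{lemHom} also gives an action of
$N(L_1,s_2)\rtimes\Delta$ on $E_2$. Let $H$ be the countable group of its linear
parts. By the formulas in that lemma, the elements of $H$ are fibred isometries
of $L^{\alpha_2}(Z^2;E_0)$. The linear parts of the action of $\Gamma$ are fibred
isometries of $L^{\alpha_1}(Z;E_2)$ whose fields take values in $H$. Indeed, the
field of $f\,(g_1,g_2)$ at $z_1$ is the linear part of $f(g_1z_1,\cdot)\,g_2$.

Lemma \ref{lemStable}, with the exponents $\alpha_1<\alpha_2<q$, embeds $E_2$
into $L^{\alpha_1}(\Omega';\ell^q(E_0))$, equivariantly under $H$. Doing this in
each fibre, we obtain a $\Gamma$-equivariant linear isometric embedding
\[
L^{\alpha_1}(Z;E_2)\longrightarrow L^{\alpha_1}(Z\times\Omega';\ell^q(E_0)),
\]
where $\Gamma$ acts on the target by fibred isometries. Lemma \ref{lemStable},
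now with the exponents $p<\alpha_1<q$, embeds this target equivariantly into
$L^p(\Omega;\ell^q(\ell^q(E_0)))$, which is isometric to $L^p(L^q)$. The image of
the cocycle of $\Gamma$ under these two embeddings is an unbounded cocycle.
\end{proof}

\begin{rem}
Among the pairs $p\le q$, Theorem \ref{thmMain} covers all those for which such a
group can exist. For $p=q$ the space is an $L^p$ space. For $p\le q\le2$, the
kernel $\|x-y\|^p$ is conditionally negative definite on $L^q$, and hence on
$L^p(L^q)$ by integration. So every group with property (T) has bounded orbits
on that space.
\end{rem}

\section{Cohomology of a nonsingular action}\label{secCohom}

A nonsingular action of a countable group $\Gamma$ on $(X,\mu)$ gives, for each
$r$, the Koopman representation
$\pi_r(\gamma)\xi=(d\gamma_*\mu/d\mu)^{1/r}\,\xi\circ\gamma^{-1}$ on $L^r(X)$.

\begin{theorem}\label{thmCohom}
Let $\alpha>2$ be rational. There are a finitely generated group $\Gamma$ with
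property (T) and a nonsingular action of $\Gamma$ such that, for $1<r<\infty$,
\[
H^1(\Gamma,\pi_r)\ne0\quad\text{if and only if}\quad r=\alpha .
\]
\end{theorem}

\begin{proof}
Write $\alpha=n/s$ with $n\ge3$, and use the notation of Section \ref{secT}. The
group
\[
\Gamma=N(L_0,s)\rtimes\Delta=\cC\rtimes(\cF\rtimes\Delta)
\]
has property (T) by Proposition \ref{propT}. Let
$X=Z\times\{\pm e_1,\dots,\pm e_6\}$, with the product of $\mu$ and the uniform
measure. Let $\cC$ act trivially, let $u\in\cF$ act by $(z,e)\mapsto(z,u(z)e)$,
and let $\Delta$ act on the first coordinate.

Identify $\mathbb R^6$ with the odd functions on $\{\pm e_i\}$. Lemma
\ref{lemHom}, applied to the natural action of $L_0$ on $\ell^\alpha_6$, gives an
unbounded cocycle for $\pi_\alpha$. So $H^1(\Gamma,\pi_\alpha)\ne0$.

Now let $r\ne\alpha$, and let $b$ be a cocycle for $\pi_r$. The group
$\cF\rtimes\Delta$ is a cocompact lattice in $Q$, so it has $FL^r$. After
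subtracting a coboundary, we may assume that $b$ vanishes on it. Then
$b\colon\cC\to L^r(X)$ is additive and equivariant under $\cF\rtimes\Delta$.

For a section $A\subset V$, put $m(A)=\|b(\iota_A(e_1))\|^r$. The element
$\iota_A(-I)$ changes the sign of $b(\iota_A(e_1))$, and it fixes the points of
$X$ which do not lie over the image of $A$ in $Z$. So $b(\iota_A(e_1))$ is
supported over that image, and $m$ is finitely additive. It is also
$\Delta$-invariant, and $m(TA)=2^{sr}m(A)$ by \eqref{eqIota}.

The function $g\mapsto m(gA)$ is locally constant on the compact space
$\Delta\backslash S$. Its integral $\bar m(A)$ is therefore finite, and $\bar m$
is additive and $S$-invariant. By \eqref{eqTiling},
\[
2^{sr}\,\bar m(D)=\bar m(TD)=2^n\,\bar m(D).
\]
Since $sr\ne n$, we get $\bar m(D)=0$, that is, $b(gf)=0$ for all $g\in S$. By
equivariance under $\cF$, the map $b$ vanishes on the $Q$-orbit of $f$. By Lemma
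\ref{lemOrbit}, it vanishes on $\cC$, and hence on $\Gamma$.
\end{proof}

\end{document}
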